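\documentclass[a4paper, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsfonts}
\usepackage{enumerate}
\usepackage[margin=2.25cm]{geometry}
\usepackage{hyperref}

\title{Approximation properties for one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{One-relator groups, Haagerup property, weak amenability, sofic groups}
\subjclass[2020]{20F05, 20F65, 46L05, 57M20}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EE}{\mathcal{E}}
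\newcommand{\h}{\widehat}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{abstract}
We prove that every one-relator group has the Haagerup property, is weakly amenable with Cowling-Haagerup constant $1$ and is sofic. This follows from a structure theorem: every one-relator group can be built from free products of cyclic groups using only increasing unions and extensions with quotient $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

Amenability has several weak forms which hold for free groups and still carry much analytic information. The \emph{Haagerup property} and \emph{weak amenability} both originate in U. Haagerup's work \cite{Ha} on the reduced C*-algebra of a free group, the second one being formalized in \cite{CH}. \emph{Soficity} and \emph{hyperlinearity} ask instead for approximate finite models of the group, see \cite{Pe}. A basic way of establishing any of these is to assemble the group from simpler pieces by operations which preserve the property.

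A. Freslon studied such operations in \cite{Fr}, in the generality of discrete quantum groups. They include inductive limits, free products amalgamated over a finite subgroup and the passage from a co-amenable subgroup to the ambient group. He also points out where this approach stops. The group $\Z^{2}\rtimes SL(2, \Z)$ is an amalgamated free product of two amenable groups over an infinite subgroup, and it has neither the Haagerup property nor weak amenability.

Groups with a single defining relation are the classical test case for this difficulty. The Magnus-Moldavanskii hierarchy describes them through iterated HNN extensions over free subgroups. This suffices for properties which pass to arbitrary HNN extensions, and it gave K-amenability \cite{BBV} and exactness \cite{Gu}, but it does not apply to the properties above. Whether all one-relator groups have the Haagerup property is asked in \cite[Ch 7]{CCJJV}, and whether they are all sofic is a question of N. Brown recorded in \cite{Pe}.

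Positive answers were obtained for several families. S. Gal and T. Januszkiewicz proved the Haagerup property for Baumslag-Solitar groups \cite{GJ}, and J. Bannon proved that Baumslag's group $\langle a, t \mid a^{a^{t}} = a^{2}\rangle$ is sofic \cite{Ban}. Building on \cite{Wi} and \cite{Li}, D. Kielak and M. Linton showed in \cite{KL} that one-relator groups with torsion or with negative immersions are virtually free-by-cyclic, which implies all the properties under consideration. To our knowledge, the general case was open for each of them. We settle it here.

\begin{thmA}
Every one-relator group has the Haagerup property, is weakly amenable with Cowling-Haagerup constant $1$ and is sofic.
\end{thmA}

The proof uses no new permanence property. We show instead that amalgamation can be avoided altogether, so that inductive limits and co-amenability are enough.

\begin{thmB}
Let $\EE$ be a class of groups, closed under isomorphism, such that
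\begin{itemize}
\item $\EE$ contains the finitely generated free products of cyclic groups,
\item an increasing union of groups of $\EE$ is in $\EE$,
\item if $N\in \EE$ is normal in $G$ and $G/N\simeq \Z$, then $G\in \EE$.
\end{itemize}
Then, $\EE$ contains every one-relator group. For the torsion-free ones, free groups suffice in the first condition.
\end{thmB}

The natural attempt is to pass to the kernel of a homomorphism to $\Z$, then to a finitely generated subgroup of the kernel, and to repeat. The problem is termination. After one step, Baumslag's group produces the groups
\begin{equation*}
\langle a_{0}, \dots, a_{p} \mid a_{i}^{a_{i+1}} = a_{i}^{2},\ 0\leqslant i < p\rangle
\end{equation*}
with $p$ arbitrarily large. Every homomorphism from such a group to $\Z$ kills $a_{0}, \dots, a_{p-1}$. The next step therefore simplifies only the last relator, and it replaces each of the others by arbitrarily many copies. In particular, induction on the length of the relators breaks down.

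Our solution is to let the process run forever and to study its inverse limit. This is a compact $2$-complex on which every locally constant cocycle is a coboundary. By compactness there is a \emph{minimal} subcomplex with this property which still contains a non-embedded cell, and we prove that such an object cannot exist. The towers of cyclic covers that we use, as well as the idea of lifting an extremal edge through them, are due to J. Howie \cite{Ho1, Ho2}, who adapted them from $3$-manifold topology. For finite towers, our Theorem \ref{thm:acyclic} is essentially his result, and it is closely related to S. Brodski\u{\i}'s theorem \cite{Br} that torsion-free one-relator groups are locally indicable. What is new is the treatment of infinite towers, where no Euler characteristic is available. Proposition \ref{prop:degreezero} takes the place of the dimension count.

The paper is organized as follows. Section \ref{sec:preliminaries} collects the permanence results we need and sets up complexes, towers and their limits. Section \ref{sec:acyclic} contains the main argument, which shows that the cells of an acyclic limit are embedded. In Section \ref{sec:structure} we deduce Theorem B, for a class of $2$-complexes containing those of one-relator presentations, and we end with Theorem A and some consequences for operator algebras.

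\section{Preliminaries}\label{sec:preliminaries}

All groups are countable and discrete. A one-relator group is a group $\langle S \mid r\rangle$ with $S$ finite. An infinite $S$ only adds an increasing union, so that Theorems A and B extend to that case.

\subsection{Approximation properties}

A group $G$ has the \emph{Haagerup property} if the constant function $1$ is a pointwise limit of positive definite functions vanishing at infinity. Its \emph{Cowling-Haagerup constant} $\Lambda_{cb}(G)$ is the infimum of the numbers $C$ such that $1$ is a pointwise limit of finitely supported functions of completely bounded multiplier norm at most $C$. The group is \emph{weakly amenable} if this constant is finite. We refer to \cite{Pe} for soficity. These definitions will only be used through the following known facts.

\begin{prop}\label{prop:permanence}
Let $(P)$ be the Haagerup property, the property $\Lambda_{cb} = 1$ or soficity.
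\begin{enumerate}
\item Free groups have $(P)$.
\item Property $(P)$ passes to subgroups and to increasing unions.
\item If $N$ is normal in $G$, $N$ has $(P)$ and $G/N$ is amenable, then $G$ has $(P)$.
\end{enumerate}
\end{prop}

For the Haagerup property, see \cite{Ha} and \cite[Sec 6.1]{CCJJV}. For weak amenability, the first point is in \cite{DH}, the second in \cite[Sec 3.1]{Fr} and the third in \cite[Par 4.10]{AD} or \cite[Prop 12.3.11]{BO}. For soficity, see \cite{ES2}.

\subsection{Complexes}

A \emph{complex} $Y$ consists of a set $V(Y)$ of vertices, a set $E(Y)$ of edges with origin and terminus maps $o, t : E(Y)\to V(Y)$, and a set $C(Y)$ of cells. Each cell $c$ comes with a closed edge path
\begin{equation*}
\partial c = e_{1}(c)^{\varepsilon_{1}}\cdots e_{m}(c)^{\varepsilon_{m}}, \qquad m\geqslant 1, \quad \varepsilon_{i} = \pm 1.
\end{equation*}
The indices $i$ are called \emph{positions}, and an edge \emph{lies on} $c$ if it is one of the $e_{i}(c)$. Morphisms preserve $o$, $t$ and the boundary paths, letter by letter. Paths and loops are always finite edge paths. A cell is \emph{singular} if two letters in different positions of $\partial c$ start at the same vertex.

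For $n\geqslant 1$, let $G_{n}(Y, v)$ be the fundamental group at $v$ of the space obtained from the underlying graph by gluing a disc along $(\partial c)^{n}$ for each cell $c$. Thus $G_{1}(Y, v) = \pi_{1}(Y, v)$. The other values of $n$ will take care of torsion.

A function $\alpha$ on the edges is extended to paths by taking signed sums. It is a \emph{cocycle} if $\alpha(\partial c) = 0$ for every cell $c$. The \emph{coboundary} of a function $\phi$ on the vertices is $\delta\phi = \phi\circ t - \phi\circ o$.

\begin{de}
Let $S$ be a set of cells. A pair $(c, e)$ is \emph{exposed in $S$} if $c\in S$ and the edge $e$ lies on $c$, possibly several times, but on no other cell of $S$. If $K\subset Y$ is a subcomplex, we say that $(Y, K)$ is \emph{reducible} if every non-empty finite set of cells outside $K$ has an exposed pair whose edge is outside $K$.
\end{de}

\begin{de}
A finite connected complex $X$ is \emph{admissible} if
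\begin{enumerate}[({A}1)]
\item $\pi_{1}(X)$ is torsion-free,
\item each $\partial c$ is cyclically reduced, and no non-empty proper subpath of a cyclic permutation of $\partial c$ is a null-homotopic loop,
\item every non-empty set of cells has an exposed pair.
\end{enumerate}
\end{de}

\begin{ex}\label{ex:onerelator}
Let $w$ be a non-empty cyclically reduced word on $S$ which is not a proper power, and let $X$ be the presentation complex of $\langle S \mid w\rangle$. This group is torsion-free by \cite{KMS}, and C. Weinbaum proved in \cite{We} that no non-empty proper subword of a cyclically reduced relator is trivial in the corresponding one-relator group. Since there is only one cell, (A3) is clear. Hence, $X$ is admissible and $G_{n}(X) = \langle S \mid w^{n}\rangle$. Every one-relator group is either free or of this form.
\end{ex}

\begin{ex}\label{ex:hnn}
Let $X$ be admissible with one vertex and let $u$, $u'$ be shortest words representing two non-trivial elements of $\pi_{1}(X)$. Add an edge $s$ and a cell with boundary $sus^{-1}u'$. The new fundamental group is an HNN extension, so that it is torsion-free and contains $\pi_{1}(X)$. A non-empty proper cyclic subword of the new relator either has non-zero exponent sum in $s$, or is a subword of $u$ or $u'$, or is the complement of such a subword. It is non-trivial in each case, and the new complex is again admissible. This covers all iterated HNN extensions of a finitely generated free group over cyclic subgroups.
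\end{ex}

From now on, $X$ is a fixed admissible complex. If $Y$ is equipped with a morphism to $X$, a loop of $Y$ is called \emph{essential} if its image in $X$ is not null-homotopic. Condition (A2) has two consequences for a cell $c$ of $Y$. First, a closed non-empty proper cyclic subpath of $\partial c$ is essential. Second, if $c$ is not singular, then no edge occurs twice in $\partial c$. Indeed, the only closed path repeating an edge but no vertex is $ee^{-1}$, which is not reduced.

\subsection{Towers}

Let $\theta : E(Y)\to \Z$ be a cocycle. The associated cyclic cover $Y^{\theta}$ has vertices $V(Y)\times \Z$, edges $E(Y)\times\Z$ and cells $C(Y)\times\Z$. The edge $(e, j)$ goes from $(o(e), j)$ to $(t(e), j + \theta(e))$, and $\partial (c, j)$ is the lift of $\partial c$ starting at height $j$. There are therefore integers $d_{i}(c)$ such that
\begin{equation*}
e_{i}(c, j) = (e_{i}(c), j + d_{i}(c)).
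\end{equation*}
The pull-back of $\theta$ to $Y^{\theta}$ is the coboundary of the height. By covering theory, $G_{n}(Y^{\theta}, (v, 0))$ is the kernel of the homomorphism $G_{n}(Y, v)\to \Z$ induced by $\theta$.

\begin{de}
A \emph{tower} is a sequence of finite complexes $(Y_{k})_{k\geqslant 0}$, where $Y_{0} = X$ and $Y_{k+1}$ is a subcomplex of $Y_{k}^{\theta_{k}}$ for some integral cocycle $\theta_{k}$ on $Y_{k}$. A \emph{floor} is a complex occurring in some tower, together with its morphism to $X$.
\end{de}

Taking $\theta_{k} = 0$, we see that a subcomplex of a floor is a floor and that any finite tower can be continued by a constant sequence. The next two lemmas are standard in the theory of towers \cite{Ho1, Ho2}.

\begin{lem}\label{lem:lift}
Let $S$ be a finite set of cells of $Y^{\theta}$ and let $(c, e)$ be exposed in the image of $S$ in $Y$. Set
\begin{equation*}
P = \{i : e_{i}(c) = e\}, \qquad d = \max_{i\in P}d_{i}(c), \qquad j = \max\{j' : (c, j')\in S\}.
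\end{equation*}
Then, $((c, j), (e, j+d))$ is exposed in $S$, and this edge occurs exactly in the positions $i\in P$ such that $d_{i}(c) = d$. The same holds with minima instead of maxima. In particular, every floor satisfies \emph{(A3)}.
\end{lem}

\begin{proof}
A cell of $S$ containing $(e, j+d)$ in position $i$ projects to $c$. It is therefore of the form $(c, j')$, with $i\in P$ and $j' + d_{i}(c) = j + d$. This forces $j' = j$ and $d_{i}(c) = d$.
\end{proof}

\begin{lem}\label{lem:collapse}
Let $Y$ be a floor without singular cells.
\begin{enumerate}
\item If $(Y, K)$ is reducible, then $G_{n}(K, v)\to G_{n}(Y, v)$ is injective for every vertex $v$ of $K$.
\item Each $G_{n}(Y, v)$ is a free product of finitely many copies of $\Z$ and $\Z/n\Z$. In particular, $\pi_{1}(Y, v)$ is free.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(c, e)$ be exposed in the set of all cells outside $K$, with $e$ outside $K$. Then $e$ occurs once in $\partial c$ and lies on no other cell of $Y$. Removing $c$ and $e$ does not disconnect anything and, by a Tietze transformation, removes a free factor $\Z/n\Z$ from the group of the component of $c$. Repeating this, we reach a complex obtained from $K$ by adding vertices and edges. Its group at $v$ has $G_{n}(K, v)$ as a free factor, which proves the first point. For the second one, take $K = \{v\}$, so that the process ends with a finite graph.
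\end{proof}

\subsection{Limits of towers}

The \emph{limit} $\h{Y}$ of a tower is the complex whose sets of vertices, edges and cells are the inverse limits of those of the $Y_{k}$. These are compact totally disconnected spaces and the structure maps are continuous. A subcomplex $Z\subset \h{Y}$ is \emph{closed} if $V(Z)$, $E(Z)$ and $C(Z)$ are closed. It is then the inverse limit of its images $Z_{k}\subset Y_{k}$, which are floors.

A locally constant function on $V(Z)$ or $E(Z)$ factors through some $Z_{k}$. It therefore extends to a locally constant function on $\h{Y}$, and there are only countably many such functions with rational values. \emph{On a closed subcomplex, cocycles and coboundaries will always be understood to come from locally constant functions with rational values.}

\begin{de}
A closed subcomplex $Z\subset \h{Y}$ is \emph{acyclic} if every cocycle on $Z$ is a coboundary.
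\end{de}

This is the vanishing of the first rational \v{C}ech cohomology group, and nothing is required in other degrees. Let us stress that it does not force any $Z_{k}$ to have trivial first cohomology, even for graphs. One can for instance have non-abelian free groups $\pi_{1}(Z_{k})$, each mapping into the commutator subgroup of the previous one.

A cell of $\h{Y}$ is singular if and only if all its images are, and singular cells form a closed set. Since an inverse limit of non-empty finite sets is non-empty, we get the following: if $\h{Y}$ (resp. $Z$) has no singular cell, then $Y_{k}$ (resp. $Z_{k}$) has none for all large $k$.

\section{Acyclic limits}\label{sec:acyclic}

This section is devoted to the proof of the following result.

\begin{thm}\label{thm:acyclic}
An acyclic closed subcomplex of the limit of a tower has no singular cell.
\end{thm}

We first gather three lemmas, which allow us to choose a minimal counterexample and to remove a piece from it. The case where this piece behaves like the edge of a free product is the heart of the matter and is treated in the second part. Throughout, $\h{Y}$ is the limit of a fixed tower.

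\subsection{First results}

\begin{lem}\label{lem:chain}
The intersection of a totally ordered family of acyclic closed subcomplexes is acyclic.
\end{lem}

\begin{proof}
Extend a cocycle $\alpha$ on the intersection to a locally constant function on $E(\h{Y})$. The set of cells $c$ such that $\alpha(\partial c)\neq 0$ is compact and misses the intersection, hence it misses some member of the family. On that member $\alpha$ is a cocycle, hence a coboundary, and we restrict back.
\end{proof}

\begin{lem}\label{lem:noloop}
An acyclic closed subcomplex $Z$ without singular cells contains no essential loop.
\end{lem}

\begin{proof}
Let $\gamma$ be a loop of $Z$ based at $v$, with images $\gamma_{k}$ and $v_{k}$ in $Z_{k}$. By Lemma \ref{lem:collapse}, the group $F_{k} = \pi_{1}(Z_{k}, v_{k})$ is free of finite rank for all large $k$. A cocycle on $Z_{k}$ pulls back to $\delta\phi$ on $Z$, and $\phi$ factors through some $Z_{l}$. As $Z\to Z_{l}$ is onto, the cocycle is already a coboundary on $Z_{l}$. The space of cocycles on $Z_{k}$ being finite-dimensional, a single $l > k$ works for all of them. This means that $F_{l}$ maps into $[F_{k}, F_{k}]$. Iterating, we see that the class of $\gamma_{k}$ belongs to every term of the derived series of $F_{k}$. Free groups are residually solvable, so that $\gamma_{k}$ is null-homotopic.
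\end{proof}

The piece that we will remove is a family of cells, each having an edge of its own.

\begin{de}
A \emph{sheet} of a closed subcomplex $Z$ is given by a non-empty clopen set $I\subset C(Z)$ of cells lying over the same cell of $X$ and a non-empty set $P$ of positions, such that
\begin{enumerate}
\item for $x\in I$, the edge $e_{x} = e_{i}(x)$ does not depend on $i\in P$,
\item if $x\in I$, $y\in C(Z)$ and $e_{j}(y) = e_{x}$, then $y = x$ and $j\in P$,
\item the set $J = \{e_{x} : x\in I\}$ is clopen in $E(Z)$.
\end{enumerate}
Its \emph{degree} is $D = \sum_{i\in P}\varepsilon_{i}$. Its \emph{complement} is the closed subcomplex $Z'$ obtained by removing $I$ and $J$ and keeping all the vertices.
\end{de}

Note that $x\mapsto e_{x}$ is a homeomorphism from $I$ to $J$, and that $e_{j}(x)$ is an edge of $Z'$ for $x\in I$ and $j\notin P$.

\begin{lem}\label{lem:sheet}
Let $Z$ be a closed subcomplex with at least one cell, in which every edge lies on a cell. Then, $Z$ has a sheet.
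\end{lem}

\begin{proof}
By Lemma \ref{lem:lift}, each $C(Z_{k})$ has an exposed pair. Among all $k$ and all these pairs, choose $(c, e)$ such that the set $P$ of positions of $e$ in $\partial c$ has minimal cardinality. The cell $c$ has at least one lift in $Z_{k+1}$. By Lemma \ref{lem:lift} and minimality, $d_{i}(c)$ takes the same value $d$ for all $i\in P$. It follows that for \emph{every} lift $(c, j)$ in $Z_{k+1}$, the pair $((c, j), (e, j+d))$ is exposed in $C(Z_{k+1})$, with the same set of positions $P$. These pairs are again minimal, so that the argument can be repeated at all subsequent levels.

Let $I$ be the preimage of $c$ in $C(Z)$. Conditions (1) and (2) hold at every level $l\geqslant k$, hence in the limit. Since every edge lies on a cell, $J$ is the preimage of $e$ in $E(Z)$, which is clopen.
\end{proof}

\subsection{Sheets of degree zero}

In degree zero, each cell of the sheet will turn out to join two different components of $Z'$ and to impose one linear relation on their cohomology. For a finite complex, one would conclude by observing that a tree has more vertices than edges. The next proposition is a substitute for this count.

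\begin{prop}\label{prop:degreezero}
Let $Z$ be an acyclic closed subcomplex with a sheet of degree $0$. Then, the complement $Z'$ has an acyclic closed subcomplex containing an essential loop.
\end{prop}

We keep these assumptions until the end of the proof and start with some notation. For $x\in I$, the \emph{ends} of $x$ are $x^{+} = t(e_{x})$ and $x^{-} = o(e_{x})$. A locally constant function on $V(Z)$ is \emph{invariant} if it takes the same value at both endpoints of every edge of $Z'$, and a clopen set is invariant if its indicator function is. If $s$ is invariant and $\alpha$ is a cocycle on $Z'$, then $s\alpha : e\mapsto s(o(e))\alpha(e)$ is again a cocycle on $Z'$.

\begin{lem}\label{lem:potential}
For every locally constant $f : I\to \Z$, there is an invariant function $\phi : V(Z)\to \Z$ such that $\phi(x^{+}) - \phi(x^{-}) = f(x)$ for all $x\in I$. For every locally constant $q : I\to \Q^{\times}$, there is an invariant function $s : V(Z)\to \Q^{\times}$ such that $s(x^{+})/s(x^{-}) = q(x)$ for all $x\in I$.
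\end{lem}

\begin{proof}
Because $D = 0$, the function equal to $f(x)$ on $e_{x}$ and to $0$ outside $J$ is a cocycle on $Z$. It is therefore of the form $\delta\psi$ and, since it has integer values, we can take $\phi = \lfloor\psi\rfloor$. For the second statement, let $q_{1}, \dots, q_{p}$ be the values of $q$, let $\phi_{i}$ correspond to the indicator function of $\{q = q_{i}\}$ and set $s = \prod_{i} q_{i}^{\phi_{i}}$.
\end{proof}

Taking $f = 1$, we see that no path of $Z'$ joins $x^{-}$ to $x^{+}$. The successive occurrences of $e_{x}$ in $\partial x$ must then have alternating signs and, up to a cyclic permutation which does not depend on $x$,
\begin{equation}\label{eq:boundary}
\partial x = e_{x}\, u_{1}^{+}(x)\, e_{x}^{-1}\, u_{1}^{-}(x) \cdots e_{x}\, u_{p}^{+}(x)\, e_{x}^{-1}\, u_{p}^{-}(x),
\end{equation}
where $p\geqslant 1$ and $u_{i}^{\pm}(x)$ is a loop of $Z'$ based at $x^{\pm}$. By (A2), all these loops are non-empty and essential.

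For a cocycle $\alpha$ on $Z'$, define two locally constant functions on $I$ by
\begin{equation*}
\alpha^{\pm}(x) = \sum_{i=1}^{p}\alpha(u_{i}^{\pm}(x)).
\end{equation*}
If $s$ is invariant, then $(s\alpha)^{\pm}(x) = s(x^{\pm})\alpha^{\pm}(x)$. If $\alpha^{+} + \alpha^{-} = 0$, then by \eqref{eq:boundary} the extension of $\alpha$ by zero is a cocycle on $Z$. Since $Z$ is acyclic and coboundaries vanish on loops, we get
\begin{equation}\label{eq:extension}
\alpha^{+} + \alpha^{-} = 0 \quad\Longrightarrow\quad \alpha \text{ is a coboundary on $Z'$ and } \alpha^{+} = \alpha^{-} = 0.
\end{equation}

We will kill the cocycles of $Z'$ one after the other by shrinking an invariant set $W$. The following notion ensures that $W$ never loses all the ends.

\begin{de}
Let $W\subset V(Z)$ be an invariant clopen set and let $\beta$ be a cocycle on $Z'$ such that $\one_{W}\beta = 0$. The pair $(W, \beta)$ is \emph{balanced} if the two clopen sets
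\begin{equation*}
A^{\pm}(W, \beta) = \{x\in I : x^{\pm}\in W \text{ or } \beta^{\pm}(x)\neq 0\}
\end{equation*}
are equal and non-empty.
\end{de}

\begin{lem}\label{lem:ends}
If $(W, \beta)$ is balanced, then $W$ contains an end of some $x\in I$.
\end{lem}

\begin{proof}
Otherwise, $\beta^{+}$ and $\beta^{-}$ have the same non-empty support $A$. Apply Lemma \ref{lem:potential} to the function $q$ equal to $-\beta^{-}/\beta^{+}$ on $A$ and to $1$ elsewhere. The resulting function $s$ satisfies $(s\beta)^{+} + (s\beta)^{-} = 0$, while $(s\beta)^{+}$ does not vanish on $A$. This contradicts \eqref{eq:extension}.
\end{proof}

\begin{lem}\label{lem:step}
Let $(W, \beta)$ be balanced and let $\alpha$ be a cocycle on $Z'$. Then, there is a balanced pair $(W', \beta')$ such that $W'\subset W$ and $\one_{W'}\alpha$ is a coboundary on $Z'$.
\end{lem}

\begin{proof}
Set $A = A^{\pm}(W, \beta)$ and $\eta = \beta + \one_{W}\alpha$. Then, $\eta^{\pm}(x)$ equals $\alpha^{\pm}(x)$ if $x^{\pm}\in W$ and $\beta^{\pm}(x)$ otherwise. Let $\ell^{\pm} : I\to \{0, 1\}$ be the indicator function of the support of $\eta^{\pm}$. For each choice of sign, the definition of $A$ gives
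\begin{enumerate}[(a)]
\item if $x^{\pm}\in W$ or $\ell^{\pm}(x) = 1$, then $x\in A$,
\item if $x\in A$ and $\ell^{\pm}(x) = 0$, then $x^{\pm}\in W$.
\end{enumerate}
By Lemma \ref{lem:potential}, there is an invariant integer-valued function $\phi$ such that for all $x\in I$,
\begin{equation*}
\phi(x^{+}) + \ell^{+}(x) = \phi(x^{-}) + \ell^{-}(x).
\end{equation*}
Call this common value $L(x)$ and let $M$ be the maximum of $L$ on $A$. We set
\begin{equation*}
A' = \{x\in A : L(x) = M\}, \qquad W' = W\cap\{\phi = M\}, \qquad \beta' = \one_{\{\phi = M-1\}}\,\eta.
\end{equation*}
The set $A'$ is non-empty, $W'$ is an invariant clopen set and $\one_{W'}\beta' = 0$. Let us fix a sign and check that $A^{\pm}(W', \beta') = A'$.

If $x^{\pm}\in W'$, then $x\in A$ by (a), so that $M + \ell^{\pm}(x) = L(x)\leqslant M$. Thus,
\begin{equation}\label{eq:top}
x^{\pm}\in W' \quad\Longrightarrow\quad x\in A' \text{ and } \ell^{\pm}(x) = 0.
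\end{equation}
If $(\beta')^{\pm}(x)\neq 0$, then $\phi(x^{\pm}) = M-1$ and $\ell^{\pm}(x) = 1$, hence $x\in A'$ by (a). Conversely, let $x\in A'$. If $\ell^{\pm}(x) = 1$, then $\phi(x^{\pm}) = M-1$ and $(\beta')^{\pm}(x)\neq 0$. If $\ell^{\pm}(x) = 0$, then $\phi(x^{\pm}) = M$ and $x^{\pm}\in W'$ by (b). We have proved that $(W', \beta')$ is balanced.

Finally, \eqref{eq:top} shows that $\alpha^{\pm}(x) = \eta^{\pm}(x) = 0$ whenever $x^{\pm}\in W'$. In other words $(\one_{W'}\alpha)^{+} = (\one_{W'}\alpha)^{-} = 0$, and $\one_{W'}\alpha$ is a coboundary by \eqref{eq:extension}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:degreezero}]
Let $(\alpha_{i})_{i\geqslant 1}$ be an enumeration of the cocycles on $Z'$. Starting from the balanced pair $(V(Z), 0)$ and using Lemma \ref{lem:step} repeatedly, we obtain balanced pairs $(W_{i}, \beta_{i})$ such that the $W_{i}$ decrease and $\one_{W_{i}}\alpha_{i}$ is a coboundary. Let $Z''$ be the closed subcomplex of $Z'$ made of all vertices, edges and cells whose vertices are in $\bigcap_{i}W_{i}$.

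The set of ends is compact and meets each $W_{i}$ by Lemma \ref{lem:ends}. Hence, $Z''$ contains some end $x^{\pm}$. By invariance of the $W_{i}$, it also contains the essential loop $u_{1}^{\pm}(x)$.

It remains to see that $Z''$ is acyclic. Let $\alpha$ be a cocycle on $Z''$, extended to a locally constant function on $E(Z')$. The set of cells $c$ of $Z'$ such that $\alpha(\partial c)\neq 0$ is compact and misses $Z''$. There is therefore an $i$ such that none of these cells has its vertices in $W_{i}$. Then $\one_{W_{i}}\alpha$ is a cocycle on $Z'$, so that it equals $\alpha_{j}$ for some $j$. The coboundary $\one_{W_{j}}\alpha_{j}$ restricts to $\alpha$ on $Z''$.
\end{proof}

We now have everything needed for the main result of this section.

\begin{proof}[Proof of Theorem \ref{thm:acyclic}]
Assume that some acyclic closed subcomplex contains a singular cell. Singular cells form a compact set, so that by Lemma \ref{lem:chain} and Zorn's lemma there is a minimal such subcomplex $Z$. Minimality and Lemma \ref{lem:noloop} give:
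\begin{itemize}
\item[$(\ast)$] a proper acyclic closed subcomplex of $Z$ contains neither a singular cell nor an essential loop.
\end{itemize}
Keeping the vertices and cells of $Z$, but only those edges which lie on a cell, yields a closed subcomplex. It is acyclic because any locally constant extension to $E(Z)$ of one of its cocycles is a cocycle on $Z$. By minimality, it is equal to $Z$. Lemma \ref{lem:sheet} then provides a sheet $I$, with degree $D$ and complement $Z'$. If $D = 0$, Proposition \ref{prop:degreezero} contradicts $(\ast)$.

Assume now that $D\neq 0$. A cocycle $\alpha$ on $Z'$ extends to a cocycle on $Z$ through the formula
\begin{equation*}
\alpha(e_{x}) = -\frac{1}{D}\sum_{j\notin P}\varepsilon_{j}\alpha(e_{j}(x)), \qquad x\in I.
\end{equation*}
Hence, $Z'$ is acyclic. By $(\ast)$, it contains no essential loop and no singular cell, so that some $x\in I$ is singular. The endpoints of $e_{x}$ are joined by a path in $Z'$, for otherwise the occurrences of $e_{x}$ in $\partial x$ would have alternating signs and $D$ would be $0$. Let $\Gamma'$ be the path component of the underlying graph of $Z'$ containing these endpoints and let $\Gamma = \Gamma'\cup e_{x}$. This graph contains $\partial x$, and
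\begin{equation*}
\pi_{1}(\Gamma) = \pi_{1}(\Gamma')\ast\langle z\rangle,
\end{equation*}
where $z$ is a loop crossing $e_{x}$ once. The first factor has trivial image in $\pi_{1}(X)$. The relation $\partial x$ then shows that $z^{D}$ has trivial image, and so does $z$ by (A1). Thus $\Gamma$ contains no essential loop. But $x$ is singular, so that $\partial x$ has a closed non-empty proper subpath, which is essential by (A2). This is the desired contradiction.
\end{proof}

\section{The structure theorem}\label{sec:structure}

Let $\EE_{n}$ be the smallest isomorphism-closed class of groups which contains the free products of finitely many copies of $\Z$ and $\Z/n\Z$, is closed under increasing unions, and contains $G$ whenever it contains a normal subgroup $N$ with $G/N\simeq\Z$. In view of Example \ref{ex:onerelator}, Theorem B is a particular case of the following one.

\begin{thm}\label{thm:structure}
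If $X$ is an admissible complex, then $G_{n}(X)\in \EE_{n}$ for every $n\geqslant 1$.
\end{thm}

\subsection{Injective subcomplexes}

To use increasing unions, we have to exhaust cyclic covers by finite subcomplexes whose groups embed. This rests on a version of the Freiheitssatz. The argument is that of \cite{Ho1}, and we include it in order to cover all values of $n$.

\begin{lem}\label{lem:freiheit}
Let $Y$ be a floor, let $\theta$ be an integral cocycle on $Y$ and let $K\subset Y^{\theta}$ be a subcomplex such that $(Y^{\theta}, K)$ is reducible. Then, $G_{n}(K, v)\to G_{n}(Y^{\theta}, v)$ is injective for every vertex $v$ of $K$.
\end{lem}

\begin{proof}
Let $\gamma$ be a loop of $K$ at $v$ which is trivial in $G_{n}(Y^{\theta}, v)$. There are cells $c_{1}, \dots, c_{q}$ and paths $p_{i}$ from $v$ to the origin of $\partial c_{i}$ such that $\gamma$ has the same reduced form as
\begin{equation*}
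\prod_{i=1}^{q}p_{i}(\partial c_{i})^{\pm n}p_{i}^{-1}.
\end{equation*}
Let $Z$ be the floor spanned by $v$, $\gamma$, the $p_{i}$ and the $c_{i}$. Suppose that $Z$ carries an integral cocycle $\theta'$ which is not a coboundary. Lift the paths $p_{i}$ to $Z^{\theta'}$ starting from $(v, 0)$, and lift the cells $c_{i}$ at their endpoints. The product above lifts to a loop, hence $\gamma$ lifts to a loop with the same reduced form. The lifted data span a new floor which maps onto $Z$. It has strictly more vertices than $Z$, since otherwise the height would define a function on $V(Z)$ with coboundary $\theta'$.

The number of vertices is bounded in terms of the lengths of $\gamma$, the $p_{i}$ and the $\partial c_{i}$. After finitely many such steps, we thus reach a floor $Z_{\ast}$ on which every cocycle is a coboundary. Theorem \ref{thm:acyclic}, applied to a tower which is eventually constant and equal to $Z_{\ast}$, shows that $Z_{\ast}$ has no singular cell. Let $K_{\ast}\subset Z_{\ast}$ be the preimage of $K$. The pair $(Z_{\ast}, K_{\ast})$ is reducible by Lemma \ref{lem:lift}. The lift of $\gamma$ lies in $K_{\ast}$ and is trivial in the group of $Z_{\ast}$, hence in that of $K_{\ast}$ by Lemma \ref{lem:collapse}. Projecting back, $\gamma$ is trivial in $G_{n}(K, v)$.
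\end{proof}

\begin{lem}\label{lem:exhaustion}
Let $Y$ be a floor and let $\theta$ be an integral cocycle on $Y$. Every finite subcomplex $K_{0}\subset Y^{\theta}$ is contained in a finite subcomplex $K$ such that $(Y^{\theta}, K)$ is reducible.
\end{lem}

\begin{proof}
Using (A3) for $Y$ repeatedly, we can list its cells as $c_{1}, \dots, c_{p}$ and find edges $f_{1}, \dots, f_{p}$ such that $f_{i}$ lies on $c_{i}$ but on no $c_{l}$ with $l < i$. Let $a_{i}$ and $b_{i}$ be the minimum and the maximum of $d_{h}(c_{i})$ over the positions $h$ of $f_{i}$ in $\partial c_{i}$. We choose integers $N_{p}, N_{p-1}, \dots, N_{1}\geqslant 0$, in this order, and let $K$ be spanned by $K_{0}$ and the cells $(c_{i}, j)$ with $\vert j\vert\leqslant N_{i}$. We take $N_{i}$ so large that these cells include all the lifts of $c_{i}$ in $K_{0}$, and that
\begin{equation}\label{eq:range}
-N_{i} + a_{i}\leqslant j\leqslant N_{i} + b_{i}
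\end{equation}
for every edge $(f_{i}, j)$ which belongs to $K_{0}$ or lies on one of the chosen lifts of some $c_{l}$ with $l > i$. Then, \eqref{eq:range} holds for every edge $(f_{i}, j)$ of $K$.

Let $S$ be a non-empty finite set of cells outside $K$ and let $i$ be maximal such that $S$ contains a lift of $c_{i}$. The pair $(c_{i}, f_{i})$ is exposed in the image of $S$. If the largest $j$ such that $(c_{i}, j)\in S$ satisfies $j > N_{i}$, then $((c_{i}, j), (f_{i}, j + b_{i}))$ is exposed in $S$ by Lemma \ref{lem:lift}, and its edge is outside $K$ by \eqref{eq:range}. Otherwise the smallest such $j$ satisfies $j < -N_{i}$, and we use $(f_{i}, j + a_{i})$ instead.
\end{proof}

\begin{prop}\label{prop:descent}
Let $Y$ be a connected floor such that $G_{n}(Y)\notin \EE_{n}$ and let $\theta$ be an integral cocycle on $Y$. Then, $Y^{\theta}$ has a finite connected subcomplex $Y'$ such that $G_{n}(Y')\notin \EE_{n}$.
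\end{prop}

\begin{proof}
Fix a vertex $v$ of $Y^{\theta}$. The group $N = G_{n}(Y^{\theta}, v)$ is the kernel of a homomorphism $G_{n}(Y)\to \Z$, so that $N\notin\EE_{n}$. By Lemma \ref{lem:exhaustion}, $Y^{\theta}$ is the union of an increasing sequence of finite subcomplexes $K_{i}$ containing $v$ with $(Y^{\theta}, K_{i})$ reducible. By Lemma \ref{lem:freiheit}, $N$ is the increasing union of the groups $G_{n}(K_{i}, v)$. One of them is therefore not in $\EE_{n}$, and we let $Y'$ be the component of $v$ in the corresponding $K_{i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Assume that $G_{n}(X)\notin\EE_{n}$. By Proposition \ref{prop:descent}, we can build a tower of connected floors such that $G_{n}(Y_{k})\notin \EE_{n}$ for all $k$, choosing the cocycle $\theta_{k}$ freely at each step. We make these choices in blocks. At the beginning of a block, take a non-empty finite family of integral cocycles spanning the rational cocycles of the current floor, and use their pull-backs successively. At the end of the block, they have all become coboundaries. In this way, every rational cocycle on any $Y_{k}$ pulls back to a coboundary on some later floor.

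The limit $\h{Y}$ is acyclic. Indeed, a cocycle on $\h{Y}$ is the pull-back of a function $\alpha$ on some $E(Y_{k})$. For $l\geqslant k$, consider the set of cells of $Y_{l}$ on whose boundary the pull-back of $\alpha$ does not vanish. These finite sets form an inverse system with empty limit, hence one of them is empty. So $\alpha$ becomes a cocycle on some floor, and then a coboundary on a later one.

By Theorem \ref{thm:acyclic}, $\h{Y}$ has no singular cell, and the same is then true of $Y_{k}$ for $k$ large. Lemma \ref{lem:collapse} gives $G_{n}(Y_{k})\in \EE_{n}$, a contradiction.
\end{proof}

\begin{rem}
Increasing unions cannot be dispensed with, in the sense that a one-relator group need not be virtually free-by-solvable. All finite quotients of Baumslag's group are cyclic \cite{Ba}, and its commutator subgroup is perfect and contains the non-free group $\langle a, b\mid a^{b} = a^{2}\rangle$. Local indicability alone would not be enough either. If $F$ is a free subgroup of finite index in $SL(2, \Z)$, then $\Z^{2}\rtimes F$ is locally indicable but does not have the Haagerup property.
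\end{rem}

\subsection{Applications}

We can now return to approximation properties. The first corollary contains Theorem A, and it also applies to the groups of Example \ref{ex:hnn}.

\begin{cor}\label{cor:main}
Let $G$ be a subgroup of $G_{n}(X)$ for some admissible complex $X$, for instance a subgroup of a one-relator group. Then, $G$ has the Haagerup property, $\Lambda_{cb}(G) = 1$ and $G$ is sofic.
\end{cor}

\begin{proof}
A finitely generated free product of cyclic groups has a free normal subgroup of finite index. By Proposition \ref{prop:permanence}, each of the three properties therefore holds for all groups in $\EE_{n}$ and for their subgroups. We conclude by Theorem \ref{thm:structure}.
\end{proof}

\begin{cor}
Let $G$ be a one-relator group. Then, $C^{*}_{r}(G)$ has the completely contractive approximation property, hence the metric approximation property. The von Neumann algebra $L(G)$ has the Haagerup property and admits a trace-preserving embedding into an ultrapower of the hyperfinite $\mathrm{II}_{1}$ factor.
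\end{cor}

\begin{proof}
The statements on the approximation properties are the operator algebraic forms of $\Lambda_{cb}(G) = 1$ and of the Haagerup property, see \cite[Ch 12]{BO}. The embedding exists because sofic groups are hyperlinear \cite{ES1}.
\end{proof}

Theorem \ref{thm:structure} also gives information on the full C*-algebra. Our last statement concerns Kirchberg's local lifting property, for which we refer to \cite{FW} for recent work in the setting of discrete groups.

\begin{cor}
The full C*-algebra of a one-relator group has the local lifting property.
\end{cor}

\begin{proof}
Set $B = \mathcal{B}(\ell^{2})$. By \cite{Ki}, a C*-algebra $A$ has the local lifting property if and only if $A\otimes_{\max}B = A\otimes_{\min}B$. We check that the groups whose full C*-algebra satisfies this equality form a class as in Theorem B. It contains the free products of cyclic groups, because commutative C*-algebras have the property and it passes to full unital free products \cite{Pi}.

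Let $G$ be an increasing union of groups $G_{i}$ in the class and let $y\in \mathbb{C}[G_{i}]\otimes B$. Since $C^{*}(G_{i})\subset C^{*}(G)$, we have
\begin{equation*}
\|y\|_{C^{*}(G)\otimes_{\max}B}\leqslant \|y\|_{C^{*}(G_{i})\otimes_{\max}B} = \|y\|_{C^{*}(G_{i})\otimes_{\min}B} = \|y\|_{C^{*}(G)\otimes_{\min}B},
\end{equation*}
and such elements are dense. Finally, let $G = N\rtimes\Z$ with $N$ in the class. Full and reduced crossed products by $\Z$ coincide, so that
\begin{equation*}
C^{*}(G)\otimes_{\max}B = (C^{*}(N)\otimes_{\max}B)\rtimes\Z = (C^{*}(N)\otimes_{\min}B)\rtimes_{r}\Z = C^{*}(G)\otimes_{\min}B. \qedhere
\end{equation*}
\end{proof}

\end{document}
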